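\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\eps}{\varepsilon}

\title[A reverse Lieb--Thirring inequality]{A reverse Lieb--Thirring inequality and\\ P\'olya's conjecture for cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the sharp semiclassical lower bound for the Riesz means of Neumann eigenvalues on arbitrary open sets of finite measure, for all orders $\gamma\ge 1/2$. Kr\"oger's inequality gives this for $\gamma\ge1$. As a consequence, P\'olya's Neumann conjecture holds in every dimension for all cylinders. The same method proves it for all sectors of solids of revolution.
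\end{abstract}

\maketitle

\section{Introduction}

The inequalities of Lieb and Thirring \cite{LT} bound the Riesz means of a Schr\"odinger operator in $L^2(\R^d)$ by
\begin{equation}\label{eq:LT}
\Tr[-\Delta+V]_-^\gamma\le L_{\gamma,d}\int_{\R^d}V(x)_-^{\gamma+d/2}\dd x ,
\end{equation}
where $t_\pm=\max\{\pm t,0\}$. By Weyl's law, $L_{\gamma,d}$ cannot be smaller than
$$
L^{\cl}_{\gamma,d}=\int_{\R^d}(1-|\eta|^2)_+^\gamma\frac{\dd\eta}{(2\pi)^d}=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)} .
$$
A central question in the subject is how small $\gamma$ can be if the semiclassical approximation is to remain a true bound. For \eqref{eq:LT} one has $L_{\gamma,d}=L_{\gamma,d}^\cl$ when $\gamma\ge3/2$ \cite{LW}, but not when $\gamma<1$ \cite{HR}. Equality is conjectured for $\gamma=1$ and $d\ge3$. Frank, Hundertmark, Jex and Nam \cite{FHJN} proved $L_{1,d}/L_{1,d}^\cl\le1.456$, and Read and Schulz \cite{RS} recently reached $2/\sqrt3$.

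For a constant potential on an open set $\Omega\subset\R^d$ of finite measure, the question is older and has two sides. Let $-\Delta^{\rm D}_\Omega$ and $-\Delta^{\rm N}_\Omega$ be the Dirichlet and Neumann Laplacians, with form domains $H_0^1(\Omega)$ and $H^1(\Omega)$. One asks whether, for all $\lambda>0$,
\begin{align}
\Tr[-\Delta^{\rm D}_\Omega-\lambda]_-^\gamma&\le L^\cl_{\gamma,d}\,|\Omega|\,\lambda^{\gamma+d/2},\label{eq:D}\\
\Tr[-\Delta^{\rm N}_\Omega-\lambda]_-^\gamma&\ge L^\cl_{\gamma,d}\,|\Omega|\,\lambda^{\gamma+d/2}.\label{eq:N}
\end{align}
These statements get stronger as $\gamma$ decreases \cite{AL}. For $\gamma=0$ the left sides count the eigenvalues below $\lambda$, and the two inequalities are P\'olya's conjecture \cite{Polya}.

For $\gamma\ge1$, inequality \eqref{eq:D} is due to Berezin \cite{Berezin} and Li and Yau \cite{LY}, and \eqref{eq:N} is due to Kr\"oger \cite{Kroger}; see also \cite{Laptev}. Their proofs use the convexity of $t\mapsto t_-^\gamma$, which is lost below $\gamma=1$. In that range there are results for special geometries. P\'olya's conjecture holds for tiling domains \cite{Polya,Kellner}, for balls \cite{FLPS,FLPS2,Li} and for thin products \cite{HW}. It also holds for products in which one factor has dimension at least two and satisfies the conjecture \cite{Laptev}. The Dirichlet case has recently been announced for simply connected planar domains \cite{Wang}. For convex sets, Frank and Larson \cite{FL} obtained \eqref{eq:D} and \eqref{eq:N} down to a non-explicit exponent smaller than $1$. To our knowledge, \eqref{eq:N} was not known for general sets in dimension $d\ge2$ for any $\gamma<1$.

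We prove it for all $\gamma\ge1/2$, and we allow a potential.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and let $\Omega\subset\R^d$ be open with $0<|\Omega|<\infty$. Let $V\in L^\infty(\Omega)$ be real, with mean value $\overline V=|\Omega|^{-1}\int_\Omega V$. Then for all $\gamma\ge1/2$,
\begin{equation}\label{eq:main}
\Tr[-\Delta^{\rm N}_\Omega+V]_-^\gamma\ge L^\cl_{\gamma,d}\,|\Omega|\,\big(\,\overline V\,\big)_-^{\gamma+d/2}.
\end{equation}
In particular, \eqref{eq:N} holds for all $\gamma\ge1/2$.
\end{theorem}

The constant is sharp by Weyl's law. Nothing is assumed about the boundary or the topology of $\Omega$, so the left side may be infinite. To be precise, we write $N(\lambda,H)$ for the dimension of the spectral subspace of $H$ for $(-\infty,\lambda)$, and we set $\Tr[H]_-^\gamma=\gamma\int_0^\infty N(-s,H)s^{\gamma-1}\dd s$ for $\gamma>0$.

The exponent $1/2$ is exactly what one extra dimension contributes to the counting function. This lets us prove P\'olya's conjecture itself for two large families of domains.

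\begin{theorem}\label{thm:polya}
Let $d\ge2$ and let $\Omega\subset\R^d$ be a set of finite measure of one of the following types.
\begin{itemize}
\item[(a)] A cylinder $\Omega=\omega\times(0,T)$, where $\omega\subset\R^{d-1}$ is any open set.
\item[(b)] A sector $\Omega=\{(r\cos\theta,r\sin\theta,y):\ (r,y)\in D,\ 0<\theta<\alpha\}$, where $0<\alpha\le2\pi$ and $D\subset(0,\infty)\times\R^{d-2}$ is any open set.
\end{itemize}
Then $N(\lambda,-\Delta_\Omega^{\rm N})\ge L^\cl_{0,d}\,|\Omega|\,\lambda^{d/2}$ for all $\lambda>0$.
\end{theorem}

Part (a) covers all right prisms in $\R^3$, of any height and over any base. Part (b) with $\alpha=\pi$ covers one half of any solid of revolution, for instance half-balls, half-shells and half-tori. For circular sectors in the plane the result is in \cite{FLPS}.

The proofs rest on three ingredients.

\begin{itemize}
\item The first is the \emph{reverse Lieb--Thirring inequality} on the line, due to Glaser, Grosse and Martin \cite{GGM} and Schmincke \cite{Schmincke}. It bounds a Riesz mean of order $1/2$ from below by a quantity that is linear in the potential. It needs no sign condition and holds for matrix potentials.

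\item The second is a \emph{comparison with an operator on the whole line}. We single out one coordinate, and we extend the kinetic energy in that coordinate, together with the spectral parameter, from $\Omega$ to all of $\R^d$. The geometry then enters only through an indefinite matrix potential. This is the new step.

\item The third is the \emph{lifting argument} of Laptev and Weidl \cite{Laptev,LW}, which is also the route to higher dimensions in \cite{FHJN,RS}. We run it for lower bounds. In the remaining $d-1$ variables only a trace has to be computed, and Kr\"oger's band-limited trial functions give exactly the semiclassical value.
\end{itemize}

Sections \ref{sec:line} and \ref{sec:lift} carry out these steps, and Section \ref{sec:polya} contains the proof of Theorem \ref{thm:polya}.

\medskip

A variant of the method applies to Dirichlet boundary conditions when the domain stands on a flat face. We call an open set $\Omega\subset(0,\infty)\times\R^{d-1}$ a \emph{subgraph} if $(t,y)\in\Omega$ implies $(s,y)\in\Omega$ for all $0<s<t$.

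\begin{theorem}\label{thm:dirichlet}
Let $\Omega\subset\R^d$ be a subgraph of finite measure. Then \eqref{eq:D} holds for all $\gamma\ge1/2$. Moreover, for every $T>0$ the cylinder $\Omega\times(0,T)\subset\R^{d+1}$ satisfies P\'olya's Dirichlet conjecture.
\end{theorem}

This is proved in Section \ref{sec:dirichlet}.

Theorem \ref{thm:main} also bounds the counting function of an arbitrary set.

\begin{corollary}\label{cor:count}
For every open set $\Omega\subset\R^d$ of finite measure and all $\lambda>0$,
$$
N(\lambda,-\Delta^{\rm N}_\Omega)\ge c_d\,L^\cl_{0,d}\,|\Omega|\,\lambda^{d/2},\qquad c_d=\frac{\Gamma(3/2)\,\Gamma(1+d/2)}{\Gamma((3+d)/2)} .
$$
\end{corollary}

This follows from \eqref{eq:N} with $\gamma=1/2$, because $(\lambda-\mu)_+^{1/2}\le\lambda^{1/2}$ for $\mu\ge0$. We have $c_2=2/3$ and $c_3=3\pi/16=0.589\ldots$, whereas Kr\"oger's constant is $2/(d+2)$. In the plane, the Neumann eigenvalues $0=\mu_0\le\mu_1\le\dots$ therefore satisfy $\mu_k|\Omega|\le6\pi k$. Kr\"oger's bound is $8\pi k$ and P\'olya's conjecture is $4\pi k$. The value $c_2$ also exceeds the constant $0.627\ldots$ obtained for convex planar domains in \cite{Filonov}.

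We close by saying what is not proved here. We do not settle the Lieb--Thirring conjecture for \eqref{eq:LT}, nor P\'olya's conjecture for arbitrary domains. The method stops at $\gamma=1/2$ unless the domain is swept out by a translation or a rotation. In the Dirichlet case it needs the subgraph assumption.

\section{A reverse inequality on the line}\label{sec:line}

We use the variational principle throughout: $N(\lambda,H)$ is the supremum of the dimensions of those subspaces of a form core on which the form of $H-\lambda$ is negative definite. By the definition of the Riesz means,
\begin{equation}\label{eq:layer}
\Tr[H]_-^{1/2}=\int_0^\infty N(-p^2,H)\dd p .
\end{equation}

For smooth compactly supported potentials, the following bound is a consequence of the first matrix trace formula in \cite{LW}. We include a full proof.

\begin{proposition}\label{prop:line}
Let $Q$ be an integrable function on $\R$ with values in the Hermitian $n\times n$ matrices, and let $H_Q=-\partial_t^2-Q$ in $L^2(\R;\C^n)$. Then
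\begin{equation}\label{eq:line}
\Tr[H_Q]_-^{1/2}\ge\frac14\int_\R\tr Q(t)\dd t .
\end{equation}
\end{proposition}

\begin{proof}
Lemma \ref{lem:smooth} below gives \eqref{eq:line} for smooth compactly supported potentials. Let $\tilde Q$ be such a potential, let $0<\eps<1$, and define $R$ by $\tilde Q=(1-\eps)Q+\eps R$. As forms, $H_{\tilde Q}=(1-\eps)H_Q+\eps H_R$. Hence
$$
N(-p^2,H_{\tilde Q})\le N(-p^2,H_Q)+N(-p^2,H_R).
$$
For scalar $0\le U\in L^1(\R)$ one has $\Tr[-\partial_t^2-U]_-^{1/2}\le\frac12\int U$ by \cite{HLT}. We apply this with $U(t)=\|R(t)\|$ to each of the $n$ components. With \eqref{eq:layer} we obtain
$$
\frac14\int_\R\tr\tilde Q\dd t\le\Tr[H_Q]_-^{1/2}+\frac n{2\eps}\int_\R\|\tilde Q-(1-\eps)Q\|\dd t .
$$
Now let $\tilde Q\to(1-\eps)Q$ in $L^1$, and then let $\eps\to0$.
\end{proof}

It remains to treat the smooth case.

\begin{lemma}\label{lem:smooth}
Inequality \eqref{eq:line} holds if $Q$ is smooth and compactly supported.
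\end{lemma}

\begin{proof}
For $p\in\C\setminus\{0\}$, let $\Psi(t,p)$ be the matrix solution of $\Psi''=(p^2-Q)\Psi$ that equals $e^{pt}\one$ to the left of the support of $Q$. To the right of the support,
$$
\Psi=e^{pt}A(p)+e^{-pt}B(p).
$$
The function $M=e^{-pt}\Psi$ satisfies
$$
M(t)=\one-\int_{-\infty}^t\frac{1-e^{-2p(t-s)}}{2p}\,Q(s)M(s)\dd s,
\qquad A(p)=\one-\frac1{2p}\int_\R QM\dd s .
$$
Therefore $a=\det A$ is holomorphic in $\C\setminus\{0\}$, with at most a pole at $0$, and
\begin{equation}\label{eq:asym}
a(p)=1-\frac1{2p}\int_\R\tr Q\dd t+O(|p|^{-2})\qquad\text{as }|p|\to\infty,\ \Re p\ge0 .
\end{equation}
If $p\ne0$ is purely imaginary, then $\Psi^*\Psi'-(\Psi')^*\Psi$ does not depend on $t$. Comparing its values on the two sides of the support gives $A^*A=\one+B^*B$. Thus
\begin{equation}\label{eq:axis}
|a(p)|\ge1\qquad\text{for }p\in i\R\setminus\{0\}.
\end{equation}

Next we locate the zeros of $a$. For $\Re p>0$, the map $v\mapsto\Psi v$ identifies $\ker A(p)$ with $\ker(H_Q+p^2)$. So the zeros of $a$ in the right half-plane are the numbers $\kappa>0$ for which $-\kappa^2$ is an eigenvalue. There are finitely many of them, by \eqref{eq:asym} and because $a$ is meromorphic at $0$.

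The order of such a zero equals $r=\dim\ker A(\kappa)$. To see this, choose a basis $v_1,\dots,v_n$ of $\C^n$ whose first $r$ vectors span the kernel. The determinant vanishes to order at least $r$. The order is exactly $r$ unless the vectors
$$
A'(\kappa)v_1,\ \dots,\ A'(\kappa)v_r,\ A(\kappa)v_{r+1},\ \dots,\ A(\kappa)v_n
$$
are linearly dependent. In that case there would be $v\neq0$ and $w$ with $A(\kappa)v=0$ and $A'(\kappa)v+A(\kappa)w=0$. The function $\phi=\partial_p\Psi\,v+\Psi w$, evaluated at $p=\kappa$, would decay exponentially at both ends and solve $(H_Q+\kappa^2)\phi=-2\kappa\Psi v$. Taking the inner product with the eigenfunction $\Psi v$ gives a contradiction.

Let $-\kappa_j^2$ be the negative eigenvalues, repeated according to multiplicity, and put
\begin{equation}\label{eq:blaschke}
b(p)=\prod_j\frac{p-\kappa_j}{p+\kappa_j}=1-\frac2p\sum_j\kappa_j+O(|p|^{-2}).
\end{equation}
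The meromorphic function $b/a$ has no poles in $\Re p>0$, and it tends to $1$ at infinity in the closed right half-plane. By \eqref{eq:axis} its modulus is at most $1$ on $i\R\setminus\{0\}$, so it has no pole on the imaginary axis either. The maximum principle gives $|b/a|\le1$ for $\Re p\ge0$. As $p\to+\infty$,
$$
\frac{b(p)}{a(p)}=1-\frac2p\Big(\sum_j\kappa_j-\frac14\int_\R\tr Q\dd t\Big)+O(p^{-2}).
$$
The bracket must therefore be non-negative, which is \eqref{eq:line}.
\end{proof}

\section{Lifting to higher dimensions}\label{sec:lift}

In this section we prove Theorem \ref{thm:main}. We first lift Proposition \ref{prop:line} in a form that will also cover sectors.

Let $m\ge0$ and write points of $\R^{1+m}$ as $(t,y)$. Let $\mathcal T$ be the space of smooth functions $u\in H^1(\R^{1+m})$ that vanish for large $|t|$ and for which $u$ and $\nabla u$ are bounded. Given real functions $w,U\in L^1(\R^{1+m})$ with $w\ge0$, and given $p\ge0$, define on $\mathcal T$ the form
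\begin{equation}\label{eq:form}
q_p[u]=\int_{\R^{1+m}}\Big(|\partial_tu|^2+p^2|u|^2+w\,|\nabla_yu|^2-U|u|^2\Big)\dd t\dd y .
\end{equation}
Let $\mathcal N(p)$ be the supremum of the dimensions of subspaces of $\mathcal T$ on which $q_p$ is negative definite. It is a non-increasing function of $p$.

We shall use the identities
\begin{equation}\label{eq:product}
L^\cl_{\gamma,1}\,L^\cl_{\gamma+1/2,m}=L^\cl_{\gamma,m+1},\qquad L^\cl_{0,1}=\frac1\pi,\qquad L^\cl_{1/2,1}=\frac14,\qquad L^\cl_{\gamma,0}=1 .
\end{equation}

\begin{proposition}\label{prop:lift}
If $\int U=\lambda\int w$ with $\lambda>0$, then
$$
\int_0^\infty\mathcal N(p)\dd p\ge L^\cl_{1/2,m+1}\,\lambda^{1+m/2}\int_{\R^{1+m}}w .
$$
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the space of functions in $L^2(\R^m)$ whose Fourier transform vanishes outside the ball $\{|\eta|^2\le\lambda\}$. For $m=0$ we set $\mathcal K=\C$. Choose an orthonormal basis $(g_j)$ of $\mathcal K$. By Parseval's identity, for every $y\in\R^m$,
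\begin{equation}\label{eq:parseval}
\sum_j|g_j(y)|^2=\int_{|\eta|^2\le\lambda}\frac{\dd\eta}{(2\pi)^m},\qquad
\sum_j|\nabla g_j(y)|^2=\int_{|\eta|^2\le\lambda}|\eta|^2\frac{\dd\eta}{(2\pi)^m}.
\end{equation}
Fix $n$, with $n=1$ if $m=0$, and define a Hermitian matrix by
$$
Q_{ij}(t)=\int_{\R^m}\Big(U(t,y)\,\overline{g_i}\,g_j-w(t,y)\,\nabla\overline{g_i}\cdot\nabla g_j\Big)\dd y,\qquad1\le i,j\le n .
$$
It is integrable in $t$, since the $g_j$ and their gradients are bounded.

For $f\in C_c^\infty(\R;\C^n)$, the function $u(t,y)=\sum_{j\le n}f_j(t)g_j(y)$ belongs to $\mathcal T$. The first two terms in \eqref{eq:form} carry no weight, so orthonormality gives
$$
q_p[u]=\int_\R\Big(|f'|^2+p^2|f|^2-\langle f,Qf\rangle\Big)\dd t .
$$
Hence $\mathcal N(p)\ge N(-p^2,H_Q)$. By \eqref{eq:layer} and Proposition \ref{prop:line},
$$
\int_0^\infty\mathcal N(p)\dd p\ge\frac14\int_{\R^{1+m}}\Big(U\sum_{j\le n}|g_j|^2-w\sum_{j\le n}|\nabla g_j|^2\Big)\dd t\dd y .
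$$
We now exhaust the basis. By \eqref{eq:parseval} and dominated convergence, the right side tends to
$$
\frac14\int_{|\eta|^2\le\lambda}(\lambda-|\eta|^2)\frac{\dd\eta}{(2\pi)^m}\int w=\frac14L^\cl_{1,m}\,\lambda^{1+m/2}\int w .
$$
The claim follows from \eqref{eq:product}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with $\gamma=1/2$. We may assume that $\lambda=-\overline V$ is positive. Take $m=d-1$, $w=\one_\Omega$ and $U=-V\one_\Omega$, so that $\int U=\lambda\int w$. For every $u\in\mathcal T$,
\begin{equation}\label{eq:compare}
\int_\Omega\Big(|\nabla u|^2+(V+p^2)|u|^2\Big)\dd x\le q_p[u],
\end{equation}
because the difference of the two sides is $\int_{\R^d\setminus\Omega}(|\partial_tu|^2+p^2|u|^2)$.

Suppose that $q_p$ is negative definite on a subspace $E\subset\mathcal T$. By \eqref{eq:compare}, no non-zero element of $E$ vanishes identically on $\Omega$. So restriction to $\Omega$ maps $E$ onto a subspace of $H^1(\Omega)$ of the same dimension, on which the form of $-\Delta^{\rm N}_\Omega+V+p^2$ is negative definite. This shows that
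$$
N(-p^2,-\Delta^{\rm N}_\Omega+V)\ge\mathcal N(p).
$$
Integrating over $p$ and using \eqref{eq:layer} and Proposition \ref{prop:lift}, we obtain \eqref{eq:main} for $\gamma=1/2$.

For $\gamma>1/2$ we argue as Aizenman and Lieb \cite{AL} do. There is a constant $C_\gamma>0$ such that
\begin{equation}\label{eq:AL}
e_-^\gamma=C_\gamma\int_0^\infty(e+s)_-^{1/2}\,s^{\gamma-3/2}\dd s\qquad\text{for all }e\in\R .
\end{equation}
The case $\gamma=1/2$, applied to the potential $V+s$, reads
$$
\Tr[-\Delta^{\rm N}_\Omega+V+s]_-^{1/2}\ge|\Omega|\int_{\R^d}\big(|\eta|^2+\overline V+s\big)_-^{1/2}\frac{\dd\eta}{(2\pi)^d}.
$$
Multiplying by $C_\gamma s^{\gamma-3/2}$ and integrating over $s$ gives \eqref{eq:main}.
\end{proof}

\section{Cylinders and sectors}\label{sec:polya}

In both parts of Theorem \ref{thm:polya}, the parameter $p$ becomes the momentum along the motion that sweeps out the domain. The Neumann condition allows the value $p=0$. The sum over momenta then dominates the integral, since
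\begin{equation}\label{eq:sum}
\sum_{k\ge0}F(hk)\ge\frac1h\int_0^\infty F(p)\dd p
\end{equation}
for every $h>0$ and every non-increasing $F\ge0$.

\begin{proof}[Proof of Theorem \ref{thm:polya}]
(a) We separate variables, as in \cite{Laptev}. For different $k\ge0$, functions of the form $v(x)\cos(\pi ks/T)$ with $v\in H^1(\omega)$ are orthogonal both in $L^2(\Omega)$ and with respect to the Neumann form. Together with \eqref{eq:sum} and \eqref{eq:layer}, this gives
$$
N(\lambda,-\Delta^{\rm N}_\Omega)\ge\sum_{k\ge0}N\Big(\lambda-\frac{\pi^2k^2}{T^2},-\Delta^{\rm N}_\omega\Big)\ge\frac T\pi\Tr[-\Delta^{\rm N}_\omega-\lambda]_-^{1/2}.
$$
By Theorem \ref{thm:main} and \eqref{eq:product}, the right side is at least
$$
\frac T\pi L^\cl_{1/2,d-1}\,|\omega|\,\lambda^{d/2}=L^\cl_{0,d}\,|\Omega|\,\lambda^{d/2}.
$$

(b) Put $r=e^t$ and $\tilde D=\{(t,y):(e^t,y)\in D\}$. We apply Proposition \ref{prop:lift} with
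$$
m=d-2,\qquad w=e^{2t}\one_{\tilde D},\qquad U=\lambda w .
$$
Here $\int w=\int_Dr\dd r\dd y=|\Omega|/\alpha$.

Let $p_k=\pi k/\alpha$. Given finitely many $v_k\in\mathcal T$, define
$$
u=\sum_{k\ge0}v_k(\log r,y)\cos(p_k\theta).
$$
This function and its gradient are bounded on $\Omega$, so $u\in H^1(\Omega)$. The volume element is $e^{2t}\dd t\dd\theta\dd y$, and
$$
|\nabla u|^2=e^{-2t}\big(|\partial_tu|^2+|\partial_\theta u|^2\big)+|\nabla_yu|^2 .
$$
Set $\alpha_0=\alpha$ and $\alpha_k=\alpha/2$ for $k\ge1$. Integrating over $\theta$, we find
\begin{align*}
\int_\Omega\big(|\nabla u|^2-\lambda|u|^2\big)\dd x
&=\sum_k\alpha_k\int_{\tilde D}\Big(|\partial_tv_k|^2+p_k^2|v_k|^2+e^{2t}\big(|\nabla_yv_k|^2-\lambda|v_k|^2\big)\Big)\dd t\dd y\\
&\le\sum_k\alpha_k\,q_{p_k}[v_k].
\end{align*}
Let each $v_k$ range over a subspace on which $q_{p_k}$ is negative definite. Then the left side is negative unless all $v_k$ vanish. In particular, the map $(v_k)\mapsto u$ is injective. By \eqref{eq:sum}, Proposition \ref{prop:lift} and \eqref{eq:product},
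$$
N(\lambda,-\Delta^{\rm N}_\Omega)\ge\sum_{k\ge0}\mathcal N(p_k)\ge\frac\alpha\pi L^\cl_{1/2,d-1}\,\lambda^{d/2}\,\frac{|\Omega|}\alpha=L^\cl_{0,d}\,|\Omega|\,\lambda^{d/2}.\qedhere
$$
\end{proof}

\section{Bounds with Dirichlet boundary conditions}\label{sec:dirichlet}

For Theorem \ref{thm:dirichlet} we need the opposite of \eqref{eq:line}. This is false for general potentials. It becomes true on the half-line $\R_+=(0,\infty)$ if the potential decreases away from a Dirichlet endpoint. The same monotonicity assumption underlies Calogero's bound on the number of eigenvalues \cite{Calogero} and its operator-valued version \cite{LRS}.

\begin{proposition}\label{prop:monotone}
Let $\mathcal H$ be a separable Hilbert space. Let $Q$ be a bounded, non-increasing function on $\R_+$ with values in the non-negative operators on $\mathcal H$. Let $H_Q^{\rm D}=-\partial_t^2-Q$, with form domain $H_0^1(\R_+;\mathcal H)$. Then
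$$
\Tr[H_Q^{\rm D}]_-^{1/2}\le\frac14\int_0^\infty\tr Q(t)\dd t .
$$
\end{proposition}

\begin{proof}
We first reduce to smooth matrix potentials. Choose finite rank projections $\Pi_j$ increasing to $\one$, and put $Q_j=\Pi_jQ\Pi_j\one_{(0,j)}$. These potentials satisfy the hypotheses, and $\tr Q_j\le\tr Q$. The corresponding forms converge pointwise, so
$$
N(-p^2,H_Q^{\rm D})\le\liminf_{j\to\infty} N(-p^2,H_{Q_j}^{\rm D}).
$$
By \eqref{eq:layer} and Fatou's lemma, it suffices to treat matrix potentials with bounded support. We extend such a potential by $Q(0+)$ to $t\le0$ and convolve it with a mollifier supported in $(0,\eps)$. This preserves monotonicity, increases the potential, and changes $\int_0^\infty\tr Q$ by $O(\eps)$. So we may assume that $Q$ is smooth on $[0,\infty)$ and vanishes for $t\ge L$.

Let $\Psi$ solve $\Psi''=(p^2-Q)\Psi$ with $\Psi(0)=0$ and $\Psi'(0)=\one$. Define
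$$
J(p)=e^{-pL}\big(\Psi'(L)+p\Psi(L)\big)=\one-\int_0^Le^{-pt}Q\Psi\dd t,\qquad a(p)=\det J(p).
$$
The function $a$ is entire. For $\Re p\ge0$ and $|p|\to\infty$, the Volterra equation for $\Psi$ gives $e^{-pt}\Psi=(1-e^{-2pt})/(2p)+O(|p|^{-2})$, uniformly on $[0,L]$. Moreover, $\int_0^Le^{-2pt}Q\dd t=O(|p|^{-1})$. Hence $a$ satisfies \eqref{eq:asym}, with the integral taken over $\R_+$.

For $\kappa>0$, the kernel of $J(\kappa)$ is isomorphic to that of $H_Q^{\rm D}+\kappa^2$. So there are finitely many negative eigenvalues $-\kappa_j^2$, and $a$ vanishes at each $\kappa_j$ to at least the order of its multiplicity.

Now let $p=i\eta$ with $\eta\in\R$, and consider the matrix
$$
E(t)=(\Psi')^*\Psi'+\Psi^*(\eta^2+Q)\Psi .
$$
We have $E(0)=\one$ and $E'=\Psi^*Q'\Psi\le0$. The Wronskian $\Psi^*\Psi'-(\Psi')^*\Psi$ vanishes identically, and $Q(L)=0$. It follows that $J^*J=E(L)\le\one$, and so $|a|\le1$ on the imaginary axis.

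With $b$ as in \eqref{eq:blaschke}, the maximum principle gives $|a/b|\le1$ for $\Re p\ge0$. Expanding as $p\to+\infty$, we conclude that $\sum_j\kappa_j\le\frac14\int_0^\infty\tr Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dirichlet}]
Let $\Omega_t=\{y:(t,y)\in\Omega\}$. On $\mathcal H=L^2(\R^{d-1})$ define
$$
K=(\lambda+\Delta_y)_+^{1/2},\qquad Q(t)=K\one_{\Omega_t}K .
$$
Then $0\le Q\le\lambda$, and $Q$ is non-increasing because $\Omega$ is a subgraph. Moreover,
\begin{equation}\label{eq:traceD}
\int_0^\infty\tr Q(t)\dd t=L^\cl_{1,d-1}\,|\Omega|\,\lambda^{(d+1)/2}.
\end{equation}
We claim that for every $p>0$,
\begin{equation}\label{eq:compareD}
N(\lambda-p^2,-\Delta^{\rm D}_\Omega)\le N(-p^2,H^{\rm D}_Q).
\end{equation}

Let $E\subset C_c^\infty(\Omega)$ be a finite-dimensional subspace on which $\|\nabla u\|^2+(p^2-\lambda)\|u\|^2$ is negative definite. For $0\ne u\in E$, put $g=(-\partial_t+p)u$. Then $g$ is supported in $\Omega$, and
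$$
\|g\|^2=\|\partial_tu\|^2+p^2\|u\|^2<\lambda\|u\|^2-\|\nabla_yu\|^2\le\|Ku\|^2 .
$$
Consider the bounded operator on $L^2(\R_+;\mathcal H)$ given by
$$
(Rv)(t)=\int_0^te^{-p(t-s)}v(s)\dd s .
$$
It commutes with $K$, and $R^*g=u$. Thus $S=KR^*\one_\Omega$ satisfies $\|Sg\|>\|g\|$.

Put $v=Sg$. The map $u\mapsto v$ is injective on $E$, and
$$
\|S^*v\|\,\|g\|\ge\|Sg\|^2>\|v\|\,\|g\| .
$$
The function $f=Rv$ lies in $H_0^1(\R_+;\mathcal H)$ and solves $f'+pf=v$. Therefore
$$
\|f'\|^2+p^2\|f\|^2=\|v\|^2<\|S^*v\|^2=\|\one_\Omega Kf\|^2=\int_0^\infty\langle f,Qf\rangle\dd t .
$$
These functions $f$ form a space of dimension $\dim E$, which proves \eqref{eq:compareD}.

We integrate \eqref{eq:compareD} over $p$ and apply Proposition \ref{prop:monotone}. By \eqref{eq:traceD} and \eqref{eq:product}, this gives \eqref{eq:D} for $\gamma=1/2$. Larger exponents follow from \eqref{eq:AL}.

Finally, on the cylinder the Dirichlet condition excludes the momentum $p=0$. The sum over momenta is then dominated by the integral, and
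\begin{align*}
N\big(\lambda,-\Delta^{\rm D}_{\Omega\times(0,T)}\big)&=\sum_{k\ge1}N\Big(\lambda-\frac{\pi^2k^2}{T^2},-\Delta^{\rm D}_\Omega\Big)\\
&\le\frac T\pi\Tr[-\Delta^{\rm D}_\Omega-\lambda]_-^{1/2}\le L^\cl_{0,d+1}\,T\,|\Omega|\,\lambda^{(d+1)/2}.\qedhere
\end{align*}
\end{proof}

\end{document}
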